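\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumitem,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\N}{\mathbb{N}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cM}{\mathcal{M}}

\subjclass{46L05, 46H10 (primary); 46L35, 16N60 (secondary).}
\keywords{$C^*$-algebra, maximal ideal, dense ideal, simultaneous factorization, Cuntz comparison, extremal trace, AF algebra.}

\begin{document}

\title[Factorizations and dense maximal ideals]{Factorizations and dense maximal ideals in $C^*$-algebras}
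\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a maximal two-sided ideal of a $C^*$-algebra need not be closed, which answers a question of Ozawa. Dense maximal ideals exist in a simple AF algebra, in a continuous-trace algebra with spectrum $[0,\omega^\omega]$, and in the augmentation ideal of $C^*(\mathbb{F}_2)$. They come from a condition on weak$^*$ limits of extremal tracial states, which is sufficient for every separable $C^*$-algebra. We show that it is also necessary for separable continuous-trace algebras with finite-dimensional spectrum and for a large class of simple algebras. Both directions rest on a simultaneous factorization theorem, which describes membership of non-closed ideals in terms of Cuntz comparison.
\end{abstract}

\maketitle

\section{Introduction and Main Results}

\subsection{Maximal ideals, closed and dense.}

An \emph{ideal} of a $C^*$-algebra $A$ will mean a two-sided algebra ideal which is not assumed to be closed. It is \emph{maximal} if it is maximal among the proper ideals. Since the closure of an ideal is an ideal, a maximal ideal is either closed or dense. It cannot be dense if $A$ is unital or commutative, and in 2017 Ozawa asked whether this is always so \cite{OzawaMO}.

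\begin{question}[Ozawa]\label{qs: ozawa}
Is every maximal ideal of a $C^*$-algebra closed?
\end{question}

The question is part of the study of non-closed prime ideals. Gardella and Thiel proved that every proper ideal of a $C^*$-algebra lies in a prime ideal, and that an ideal which is maximal among the prime ideals is maximal. They record Question \ref{qs: ozawa} as open \cite[Section 2]{GT}. Gardella, Kitamura and Thiel then characterized semiprime ideals and deduced that they are self-adjoint \cite{GKT}. Thus dense prime ideals are plentiful, and they share some features of closed ideals. We know of no earlier example of a dense maximal one. The quotient by such an ideal is a simple ring equal to its Jacobson radical, and the mere existence of such rings is a theorem of S\k{a}siada \cite{SC}.

Our first result answers the question in the negative.

\begin{theorem}\label{th: examples}
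Each of the following $C^*$-algebras has a dense maximal ideal:
\begin{enumerate}[label={\normalfont{(\alph*)}}]
\item a certain continuous-trace AF algebra with spectrum $[0,\omega^\omega]$;
\item a certain simple AF algebra;
\item the augmentation ideal of the full group $C^*$-algebra $C^*(\mathbb{F}_2)$.
\end{enumerate}
\end{theorem}

The three examples have a common source. In a non-unital algebra, tracial states may lose mass in a weak$^*$ limit. What matters is whether extremal tracial states can do so many times in succession, with the fraction that survives staying away from $0$ and $1$. We measure this by a derivation in the style of Szlenk \cite{Szlenk}. Let $T(A)$ be the set of tracial states of $A$, and $\partial T(A)$ the set of its extreme points.

\begin{definition}\label{def: ladder}
Let $S\subset T(A)$ and let $m\geq 2$ be an integer. Put $S_m^0=S$ and
\[
S_m^{n+1}=\bigl\{\tau\in S:\ \lambda\tau\in\overline{S_m^n}^{\,w^*}\text{ for some }\lambda\in[1/m,1/2]\bigr\}.
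\]
We say that $S$ \emph{has long ladders} if there is $m$ such that $S_m^n\neq\emptyset$ for every $n$.
\end{definition}

\begin{theorem}\label{th: main}
Let $A$ be a separable $C^*$-algebra. If $\partial T(A)$ has long ladders, then $A$ has a dense maximal ideal.
\end{theorem}

No regularity of $A$ is assumed here. When traces control the comparison of positive elements there is a converse, and for two large classes we obtain a complete answer. We write $\cK$ for the compact operators on $\ell^2$.

\begin{theorem}\label{th: characterization}
Let $A$ be either
\begin{enumerate}[label={\normalfont{(\Roman*)}}]
\item a separable continuous-trace $C^*$-algebra whose spectrum has finite covering dimension, or
\item a non-zero hereditary subalgebra of $B\otimes\cK$, where $B$ is a simple, separable, unital $C^*$-algebra with strict comparison by tracial states and $\partial T(B)$ is non-empty and compact.
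\end{enumerate}
Then $A$ has a dense maximal ideal if and only if $\partial T(A)$ has long ladders.
\end{theorem}

It follows that the ordinal $\omega^\omega$ in Theorem \ref{th: examples} is the least possible. Below, $K^{(n)}$ is the $n$th Cantor--Bendixson derivative of $K$.

\begin{corollary}\label{cor: threshold}
Let $K$ be a non-empty compact metrizable space, and let $B$ be a simple unital AF algebra with $\partial T(B)$ homeomorphic to $K$. The following are equivalent:
\begin{enumerate}[label={\normalfont{(\alph*)}}]
\item $K^{(n)}=\emptyset$ for some $n\in\N$;
\item in every separable continuous-trace $C^*$-algebra with spectrum $K$, all maximal ideals are closed;
\item in every hereditary subalgebra of $B\otimes\cK$, all maximal ideals are closed.
\end{enumerate}
\end{corollary}

The same method gives a positive answer to Question \ref{qs: ozawa} for regular algebras with few tracial states.

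\begin{theorem}\label{th: few-traces}
Let $A$ be a separable $C^*$-algebra which has finite nuclear dimension, or is exact and $\mathcal{Z}$-stable. If $\partial T(A)$ is finite, in particular if $A$ is stable, then every maximal ideal of $A$ is closed.
\end{theorem}

Thus the existence of a dense maximal ideal is not invariant under stable isomorphism. We do not have a characterization that is valid for all $C^*$-algebras, and the following case is left open.

\begin{question}
Can a $C^*$-algebra without tracial states have a dense maximal ideal?
\end{question}

\subsection{Simultaneous factorizations.}

To show that an element lies in a non-closed ideal, one needs a single exact factorization. Traces only give a sequence of factorizations, one for each spectral level. The next theorem passes from the second kind of information to the first. We write $\langle b_1,\dots,b_r\rangle$ for the ideal generated by $b_1,\dots,b_r$, and $\precsim$ for Cuntz subequivalence.

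\begin{theorem}\label{th: factorization}
Let $A$ be a $C^*$-algebra, let $a,b_1,\dots,b_r\in A_+$ and let $L\in\N$. If
\[
(a-2^{-k})_+\precsim\bigoplus_{i=1}^r(b_i-2^{-Lk})_+\qquad\text{for all }k\in\N,
\]
then $a^{2L+2}\in\langle b_1,\dots,b_r\rangle$.
\end{theorem}

The strategy comes from Acuaviva's proof that the essential norm on the Calkin algebra of $C_0(K)$ is minimal for scattered $K$ \cite{Acuaviva}. He first obtains factorizations with uniform constants. He then makes the norms of the factors summable and adds them up, so that one pair of operators carries out all the factorizations at once \cite[Lemma 8.2]{Acuaviva}. That argument builds in turn on the Eidelheit--Yood method \cite{Ware} and on work of Arnott and Laustsen \cite{AL}.

In \cite{Acuaviva}, disjoint copies of $c_0$ keep the summands from interfering with each other. No such room is available in our setting, so we rotate each factorization until it extends the previous one. The device of doubling the matrix size to find the required unitaries is familiar from the theory of the Cuntz semigroup; compare \cite{RS}.

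\begin{rem}
Lemma \ref{lmm: converse-fact} below is a converse to Theorem \ref{th: factorization}. Together they show that some power of $a\in A_+$ lies in the ideal generated by $b\in A_+$ if and only if there are $r,L\in\N$ with $(a-2^{-k})_+\precsim(b-2^{-Lk})_+^{\oplus r}$ for all $k$.
\end{rem}

\section{Organization}

Section \ref{sec-prel} collects background material and deduces Theorem \ref{th: examples} from Theorem \ref{th: main}. Section \ref{sec-fact} contains the proof of Theorem \ref{th: factorization}.

Sections \ref{sec-technical} and \ref{sec-main} are devoted to Theorem \ref{th: main}. The first provides compact sets of traces on which an approximate unit grows slowly, and shows that slow growth yields Cuntz comparison up to a small remainder. The second assembles these into a dense maximal ideal.

Section \ref{sec-converse} runs the argument backwards and extracts ladders from a dense maximal ideal. Section \ref{sec-sharp} applies this to prove Theorem \ref{th: characterization}, Corollary \ref{cor: threshold} and Theorem \ref{th: few-traces}.

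\section{Preliminaries and proof of Theorem \ref{th: examples}}\label{sec-prel}

We write $\widetilde A$ for the unitization of $A$ and $|x|=(x^*x)^{1/2}$. A \emph{cut-down} is an element $(a-t)_+$ with $a\geq0$ and $t>0$. AF algebras are separable by convention.

A dense ideal $I$ contains every $x$ such that $x=xe$ for some $e\in A$. Indeed, take $e'\in I$ with $\norm{e-e'}<1$; then $1-e+e'$ is invertible and $x(1-e+e')=xe'\in I$. In particular, $I$ contains all cut-downs.

For positive matrices $a,b$ over $A$, we write $a\precsim b$ if $a=\lim x_n^*bx_n$ for some matrices $x_n$ over $A$, and $a\sim b$ if $a\precsim b\precsim a$. A \emph{trace} is a lower semicontinuous, additive, positively homogeneous map $\tau:A_+\to[0,\infty]$ with $\tau(x^*x)=\tau(xx^*)$. Its norm is its supremum over the positive contractions, and bounded traces are regarded as elements of $A^*$. Traces extend to matrices, and we put $d_\tau(a)=\lim_n\tau(a^{1/n})$. The following facts are standard; see \cite{Rordam92, ERS}.

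\begin{enumerate}[label={\normalfont{(C\arabic*)}}]
\item\label{C1} We have $x^*x\sim xx^*$ and $a+b\precsim a\oplus b$, and $a\precsim b$ whenever $0\leq a\in\overline{bAb}$. Hence $|x+y|\precsim|x|\oplus|y|$ and $|uxv|\precsim|x|$.
\item\label{C2} If $a,b\geq0$ and $a\leq b+t1$ with $t\geq 0$, then $(a-t)_+\precsim b$. In particular, $a\leq b$ implies $(a-t)_+\precsim(b-t)_+$.
\item\label{C3} If $a\precsim b$ in $A$ and $\varepsilon>0$, then $(a-\varepsilon)_+=x^*x$ for some $x\in\overline{bA}$.
\item\label{C4} The function $d_\tau$ respects $\precsim$ and is additive on direct sums. Moreover, $d_\tau(\sum_k a_k)\leq\sum_k d_\tau(a_k)$ for convergent series of positive elements.
\end{enumerate}

Let $\phi_k$ be the continuous function which is $0$ on $[0,2^{-k-1}]$, is $1$ on $[2^{-k},\infty)$ and is affine in between. When $A$ is separable, $h$ will denote a strictly positive contraction in $A$, and we set
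\[
e_k=\phi_k(h),\qquad A_k=\overline{e_kAe_k}\qquad(k\in\N).
\]
Then $(e_k)$ is an increasing approximate unit, $e_k\sim(h-2^{-k-1})_+$, and $e_{k+1}$ acts as a unit on $A_k$. For every trace $\tau$,
\begin{equation}\label{eq: rank}
d_\tau\bigl((h-2^{-k})_+\bigr)\leq\tau(e_k)\qquad\text{and}\qquad d_\tau(a)\leq\tau(e_{k+1})\quad(0\leq a\in A_k).
\end{equation}
By \ref{C2}, each cut-down is Cuntz subequivalent to $e_k$ for all large $k$. By \ref{C3}, it therefore has the form $z^*z$ with $zz^*\in A_k$ for some $k$. Finally, $\cF$ denotes the set of strictly increasing maps $f:\N\to\N$ with $f(j)>j$ for all $j$.

The algebras in Theorem \ref{th: characterization} come with a family of non-zero traces $(\tau_t)_{t\in K}$ indexed by a locally compact metrizable space. In case (I), $K$ is the spectrum and $\tau_t$ is the usual trace in the irreducible representation $t$. In case (II), $K=\partial T(B)$ and $\tau_t$ is the restriction of $t\otimes\mathrm{Tr}$ to $A$. In both cases, and with no restriction on the dimension of $K$, the following hold.

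\begin{enumerate}[label={\normalfont{(T\arabic*)}}]
\item\label{T1} For each cut-down $y\in A$, the function $t\mapsto\tau_t(y)$ is finite, continuous and compactly supported.
\item\label{T2} If $\tau_t$ is bounded, then $\sigma_t=\tau_t/\norm{\tau_t}$ belongs to $\partial T(A)$.
\end{enumerate}

In case (I), \ref{T1} holds because the elements of continuous trace span a dense ideal \cite[4.5]{Dixmier}. In case (II), it holds because $y=z^*z$ with $zz^*$ in some $M_n(B)$. For \ref{T2}, recall that a tracial state is extremal exactly when its GNS representation generates a factor \cite[6.8]{Dixmier}, and that a corner of a factor is a factor.

\begin{lemma}\label{lmm: realization}
Let $K$ be a compact metrizable space with $K^{(n)}\neq\emptyset$ for all $n$, and let $B$ be a simple unital AF algebra with $\partial T(B)=K$. Then each of $C(K)\otimes\cK$ and $B\otimes\cK$ has a full hereditary subalgebra $A$ such that $\partial T(A)$ has long ladders.
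\end{lemma}

\begin{proof}
The space $K$ contains a closed copy of $[0,\omega^\omega]$. If $K$ is countable, this follows from the Mazurkiewicz--Sierpi\'nski theorem, and otherwise $K$ contains a Cantor set. Define $d:K\to\N\cup\{\infty\}$ as follows. If $t\in(\omega^{n-1},\omega^n]$ has Cantor--Bendixson rank $j$ in $[0,\omega^\omega]$, put $d(t)=2^{n-j}$. Put $d=1$ at $0$, $1$ and $\omega^\omega$, and $d=\infty$ on the rest of $K$. The sets $\{d\leq r\}$ are closed, so $d$ is lower semicontinuous.

We find $A$ with $\norm{\tau_t}=d(t)$ for all $t$. In the first case, let $P_r$ be the projection onto the first $r$ coordinates of $\ell^2$, with $P_\infty=1$, and take
\[
A=\{x\in C(K,\cK):x(t)=P_{d(t)}x(t)P_{d(t)}\text{ for all }t\in K\}.
\]
Since $d$ is lower semicontinuous, the fibre of $A$ at $t$ is all of $P_{d(t)}\cK P_{d(t)}$.

In the second case, write $d=\sup_jd_j$ with continuous functions $0<d_1<d_2<\cdots$. The image of $K_0(B)$ in $C(K,\mathbb{R})$ is uniformly dense, and an element with strictly positive image is the class of a projection \cite{Effros}. Hence there are pairwise orthogonal projections $q_j\in B\otimes\cK$ such that
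\[
d_j(t)<(t\otimes\mathrm{Tr})(q_1+\dots+q_j)<d_{j+1}(t)\qquad(j\in\N,\ t\in K).
\]
Let $A$ be the hereditary subalgebra that they generate.

In both cases, a point $t\in(\omega^{n-1},\omega^n]$ of rank $j\geq1$ is the limit of points $t_i$ of rank $j-1$ in the same interval. Then $d(t_i)=2d(t)$, so $\sigma_{t_i}\to\frac12\sigma_t$ in the weak$^*$ topology by \ref{T1}. Put $S=\partial T(A)$. By \ref{T2} and induction, $\sigma_t\in S_2^j$ whenever $t$ has rank $j$. The point $\omega^n$ has rank $n$, so $S$ has long ladders.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th: examples}, assuming Theorem \ref{th: main}]
Every metrizable Choquet simplex is the trace simplex of a simple unital AF algebra \cite{Blackadar}. So (a) and (b) follow from Lemma \ref{lmm: realization} with $K=[0,\omega^\omega]$, because hereditary subalgebras of AF algebras are AF, and hereditary subalgebras of simple algebras are simple.

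For (c), let $A$ be the kernel of the trivial representation $\epsilon$ of $C^*(\mathbb{F}_2)$, and put $S=\partial T(A)$. A non-trivial finite-dimensional irreducible representation $\pi$ of $\mathbb{F}_2$ is irreducible on $A$, so its normalized trace restricts to some $\sigma_\pi\in S$.

Irreducible pairs are dense in $U(r)\times U(r)$. To see this, perturb the first unitary so that it has simple spectrum, and the second so that it has no zero entry in an eigenbasis of the first. Hence, if $\dim\pi=n$, then $\pi\oplus\epsilon^{\oplus n}$ is a pointwise limit of irreducible representations $\pi_i$ of dimension $2n$. Since $\epsilon$ vanishes on $A$, we get $\sigma_{\pi_i}\to\frac12\sigma_\pi$. By induction on $j$, every $\sigma_\pi$ belongs to $S_2^j$ for every $j$.
\end{proof}

\section{Proof of Theorem \ref{th: factorization}}\label{sec-fact}

The hypothesis gives one factorization for each spectral level of $a$. We first make these agree with one another, and then add them up.

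\begin{proof}[Proof of Theorem \ref{th: factorization}]
Pass to $M_r(A)$, with $a$ in the upper left corner and $b=b_1\oplus\dots\oplus b_r$. The ideal generated by $b$ lies in $M_r(\langle b_1,\dots,b_r\rangle)$, so we may assume that $r=1$. Put $c_0=0$ and, for $k\in\N$,
\[
c_k=\phi_k(a),\qquad s_k=2^{-L(k+2)},\qquad R_k=\overline{(b-s_k)_+A}.
\]
The $R_k$ form an increasing sequence of closed right ideals.

Apply \ref{C3} to $(a-2^{-k-2})_+\precsim(b-s_k)_+$ with $\varepsilon=2^{-k-3}$. This gives $z\in R_k$ with $z^*z=(a-3\cdot2^{-k-3})_+$. Since $\phi_k$ vanishes on $[0,2^{-k-1}]$, multiplying $z$ on the right by a continuous function of $a$ gives
\[
x_k\in R_k\qquad\text{with}\qquad x_k^*x_k=c_k.
\]
Note that $x_kc_{k+1}=x_k$, because $c_kc_{k+1}=c_k$.

Let $T_k=x_kx_{k+1}^*$, which is a contraction, and consider its Halmos dilation
\[
U_k=\begin{pmatrix}T_k&(1-T_kT_k^*)^{1/2}\\(1-T_k^*T_k)^{1/2}&-T_k^*\end{pmatrix}.
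\]
This is a unitary in $M_2(\widetilde A)$ with entries in $\mathbb{C}1+R_{k+1}$. We have
\[
T_kx_{k+1}=x_kc_{k+1}=x_k,\qquad T_k^*T_kx_{k+1}c_{k-1}=x_{k+1}c_kc_{k-1}=x_{k+1}c_{k-1}.
\]
The second identity shows that $(1-T_k^*T_k)^{1/2}x_{k+1}c_{k-1}=0$, and so
\[
U_k\begin{pmatrix}x_{k+1}\\0\end{pmatrix}c_{k-1}=\begin{pmatrix}x_k\\0\end{pmatrix}c_{k-1}.
\]
Define $y_k=U_1\cdots U_{k-1}\binom{x_k}{0}$. This column has entries in $R_k$, and it satisfies $y_k^*y_k=c_k$ and $y_{k+1}c_{k-1}=y_kc_{k-1}$. Consequently,
\begin{equation}\label{eq: coherent}
y_lc_j=y_{j+1}c_j\qquad(l\geq j+1).
\end{equation}

Now put $a_k=a^{L+1}(c_k-c_{k-1})$. Then $\sum_ka_k=a^{L+1}$ and $c_{k+1}a_k=a_k$, and $\norm{a_k}\leq2^{-(L+1)(k-1)}$ for $k\geq2$. Let
\[
Y=\sum_{k=1}^\infty y_{k+2}a_k.
\]
By \eqref{eq: coherent}, the $n$th partial sum of this series is $y_{n+2}(a_1+\dots+a_n)$. Hence $Y^*Y=a^{2L+2}$.

Let $\beta_k(t)=1/\max\{t,s_{k+2}\}$. The element $b\beta_k(b)$ acts as a left unit on $R_{k+2}$, and $\norm{\beta_k(b)}\leq2^{L(k+4)}$. So the series $Z=\sum_k\beta_k(b)y_{k+2}a_k$ converges absolutely, and $Y=bZ$. If $Z_1,Z_2\in A$ are the entries of $Z$, then
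\[
a^{2L+2}=Z_1^*b^2Z_1+Z_2^*b^2Z_2\in\langle b\rangle.\qedhere
\]
\end{proof}

The passage in the other direction is elementary.

\begin{lemma}\label{lmm: converse-fact}
Let $x=\sum_{i=1}^ru_iy_iv_i$ with $y_i\in A$ and $u_i,v_i\in\widetilde A$. There is $C>0$ such that $(|x|-Ct)_+\precsim\bigoplus_{i=1}^r(|y_i|-t)_+$ for all $t>0$.
\end{lemma}

\begin{proof}
Functional calculus gives $y_i'\in A$ with $|y_i'|=(|y_i|-t)_+$ and $\norm{y_i-y_i'}\leq t$. Put $x'=\sum_iu_iy_i'v_i$ and $C=1+2\sum_i\norm{u_i}\norm{v_i}$. Then $\norm{x-x'}\leq Ct/2$, so $x^*x\leq2x'^*x'+C^2t^2$. By \ref{C2} and \ref{C1},
\[
(|x|-Ct)_+\sim(x^*x-C^2t^2)_+\precsim|x'|\precsim\bigoplus_{i=1}^r|y_i'|.\qedhere
\]
\end{proof}

\section{Preliminary results}\label{sec-technical}

In this section $A$ is separable, $S=\partial T(A)$, and $m\geq2$ is an integer. The weak$^*$ topology is metrizable on bounded subsets of $A^*$.

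The first lemma turns a ladder into a compact set of traces. The set contains traces of large norm, and their mass can be made to appear as slowly as we wish along $(e_k)$.

\begin{lemma}\label{lmm: tree}
Let $\tau\in S_m^n$, let $k\in\N$ satisfy $\tau(e_k)>1/2$, and let $W$ be a weak$^*$ open neighbourhood of $\tau$. There is a countable weak$^*$ compact set $C\subset W$, consisting of positive multiples of elements of $S$ of norm at most $m^n$, with the following property. For all $f\in\cF$ and $l\in\N$, some $\sigma\in C$ satisfies
\[
\norm{\sigma}\geq2^n,\qquad\sigma(e_l)\leq2,\qquad\sigma(e_{f(j)})\leq4m\,\sigma(e_j)\quad\text{for all }j\geq k.
\]
\end{lemma}

\begin{proof}
We use induction on $n$. For $n=0$, take $C=\{\tau\}$.

Let $\tau\in S_m^{n+1}$. Choose $\lambda\in[1/m,1/2]$ and $\tau_i\in S_m^n$ with $\lambda^{-1}\tau_i\to\tau$; we may assume that $\lambda^{-1}\tau_i\in W$ for all $i$. Pick $k_i\geq k$ with $\tau_i(e_{k_i})>1/2$. Apply the induction hypothesis to $\tau_i$, $k_i$ and a small neighbourhood of $\tau_i$, obtaining a set $C_i$. If the neighbourhoods are small enough, then each $\lambda^{-1}C_i$ lies in $W$, and every neighbourhood of $\tau$ contains $\lambda^{-1}C_i$ for all large $i$. Hence
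\[
C=\{\tau\}\cup\bigcup_i\lambda^{-1}C_i
\]
is countable and compact, and its members have norm at most $m^{n+1}$.

Given $f$ and $l$, fix $i$ so large that $\sigma(e_l)\leq2$ and $\sigma(e_k)>1/2$ for all $\sigma\in\lambda^{-1}C_i$. Take $\sigma'\in C_i$ as in the induction hypothesis, for the function $f$ and the level $f(k_i)$. Put $\sigma=\lambda^{-1}\sigma'$. Then $\norm{\sigma}\geq2^{n+1}$, and the last inequality of the lemma holds for $j\geq k_i$. For $k\leq j<k_i$,
\[
\sigma(e_{f(j)})\leq\lambda^{-1}\sigma'(e_{f(k_i)})\leq2m\leq4m\,\sigma(e_j).\qedhere
\]
\end{proof}

An inequality between traces need not imply Cuntz comparison. For extremal traces it does so up to a remainder of small rank, because projections in a factor are compared by their traces. We need one remainder that is small on a whole compact set. The patching argument below is in the spirit of Ozawa's work on $W^*$-bundles \cite{OzawaW}.

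\begin{lemma}\label{lmm: remainder}
Let $C$ be a countable weak$^*$ compact set of positive multiples of elements of $S$. Let $k,l,M\in\N$, and suppose that
\[
\sigma(e_k)>0\qquad\text{and}\qquad\sigma(e_{l+2})\leq M\sigma(e_k)\qquad(\sigma\in C).
\]
For every $\varepsilon>0$ there is a positive contraction $w\in A_{l+1}$ such that
\[
e_l\precsim e_k^{\oplus M}\oplus(w-\tfrac14)_+\qquad\text{and}\qquad d_\sigma(w)\leq\varepsilon\quad(\sigma\in C).
\]
\end{lemma}

\begin{proof}
If $C$ is empty, take $w=e_{l+1}$. Otherwise, $\sigma(e_k)$ is bounded and bounded away from zero on $C$. Replacing each $\sigma$ by $\sigma/\sigma(e_k)$ and adjusting $\varepsilon$, we may assume that no two members of $C$ are proportional. Fix $\eta>0$ with $144\eta^2\leq\varepsilon$.

Let $\cX$ be the convex set of columns $x\in M_{M,1}(A)$ with $\norm{x}\leq1$ and entries in $\overline{e_kAe_{l+1}}$. For a column or an element $x$, write $\norm{x}_\sigma=\sigma(x^*x)^{1/2}$. For fixed $x$, this is a continuous function of $\sigma\in C$.

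Let $\sigma\in C$, with GNS representation $\pi_\sigma$ and finite factor $\cM_\sigma=\pi_\sigma(A)''$. Let $p$ and $q$ be the support projections of $\pi_\sigma(e_k)$ and $\pi_\sigma(e_{l+1})$. Then
\[
\sigma(q)\leq\sigma(e_{l+2})\leq M\sigma(e_k)\leq M\sigma(p).
\]
So there is a column $v\in M_{M,1}(p\cM_\sigma q)$ with $v^*v=q$. By Kaplansky's density theorem, $v\pi_\sigma(e_{l+1})^{1/2}$ lies in the strong closure of $\pi_\sigma(\cX)$. Hence some $x\in\cX$ has $\norm{e_{l+1}-x^*x}_\sigma<\eta$, and this inequality persists near $\sigma$. Being countable and compact, $C$ is zero-dimensional. We can therefore find a partition of $C$ into clopen sets $C_1,\dots,C_s$, and $x_1,\dots,x_s\in\cX$, such that
\begin{equation}\label{eq: local}
\norm{e_{l+1}-x_\alpha^*x_\alpha}_\sigma<\eta\qquad(\sigma\in C_\alpha).
\end{equation}

For $x\in\cX$, define a continuous function on $C$ by $F_x(\sigma)=\norm{x-x_\alpha}_\sigma^2$ for $\sigma\in C_\alpha$. We claim that $F_x<\eta^2$ on $C$ for some $x\in\cX$. Suppose not. Since $F_x(\sigma)$ is convex in $x$, the real continuous functions that dominate some $F_x$ form a convex set. It is disjoint from the open convex set $\{F:F<\eta^2\}$. The Hahn--Banach theorem gives a probability measure $\mu$ on $C$ with
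\begin{equation}\label{eq: separation}
\int F_x\,d\mu\geq\eta^2\qquad(x\in\cX).
\end{equation}
The functions $F_x$ are uniformly bounded, and $\mu$ is carried, up to arbitrarily small mass, by a finite set $C'\subset C$. Distinct extremal tracial states have disjoint GNS representations. So the image of $A$ under $\bigoplus_{\sigma\in C'}\pi_\sigma$ is strongly dense in $\bigoplus_{\sigma\in C'}\cM_\sigma$. By Kaplansky's theorem again, there is $x\in\cX$ with $F_x$ as small as we like on $C'$. This contradicts \eqref{eq: separation} and proves the claim.

Take $x$ as in the claim, and put $y=|e_{l+1}-x^*x|$ and $w=(y-\frac14)_+$. These are positive contractions in $A_{l+1}$. For $\sigma\in C_\alpha$, the trace property gives $\norm{x^*x-x_\alpha^*x_\alpha}_\sigma\leq2\norm{x-x_\alpha}_\sigma<2\eta$. With \eqref{eq: local}, this yields $\norm{y}_\sigma<3\eta$, and so
\[
d_\sigma(w)\leq16\,\sigma(y^2)\leq144\eta^2\leq\varepsilon.
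\]
Finally, $e_{l+1}\leq x^*x+y\leq x^*x+(w-\frac14)_++\frac12$, and $x^*x\sim xx^*\precsim e_k^{\oplus M}$. By \ref{C2} and \ref{C1},
\[
e_l\precsim(e_{l+1}-\tfrac12)_+\precsim e_k^{\oplus M}\oplus(w-\tfrac14)_+.\qedhere
\]
\end{proof}

\section{Proof of Theorem \ref{th: main}}\label{sec-main}

It is enough to find a proper dense ideal $I$ such that $A/I$ is singly generated as an ideal. We take for $I$ the elements whose rank stays bounded on all traces of sufficiently slow growth. The rank of $h$ is unbounded on these traces. Nevertheless, slow growth will let a fixed number of copies of $h$ absorb any given element, apart from a remainder of bounded rank.

\begin{proof}[Proof of Theorem \ref{th: main}]
Put $S=\partial T(A)$, and fix $m$ such that $S_m^n\neq\emptyset$ for all $n$. For each $n\in\N$, choose $\tau_n\in S_m^n$ and $k_n\geq n$ with $\tau_n(e_{k_n})>1/2$. Let $C_n$ be the set given by Lemma \ref{lmm: tree} for $\tau_n$ and $k_n$, with the neighbourhood chosen so that $\sigma(e_{k_n})>1/2$ on $C_n$. For $f\in\cF$, put
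\[
G_{f,n}=\bigl\{\sigma\in C_n:\ \sigma(e_{f(k_n)})\leq2\text{ and }\sigma(e_{f(j)})\leq4m\,\sigma(e_j)\text{ for all }j\geq k_n\bigr\}.
\]
This is a countable compact set, and it contains a trace of norm at least $2^n$. Let $G_f=\bigcup_nG_{f,n}$, and define
\[
I=\Bigl\{x\in A:\ \sup_{\sigma\in G_f}d_\sigma(|x|)<\infty\text{ for some }f\in\cF\Bigr\}.
\]
Since $G_{\max\{f,g\}}\subset G_f\cap G_g$, it follows from \ref{C1} and \ref{C4} that $I$ is an ideal.

\smallskip
\emph{The ideal $I$ is dense and does not contain $h$.} Fix $l\in\N$ and $f\in\cF$. If $\sigma\in G_{f,n}$ with $n\geq l$, then $d_\sigma(e_l)\leq\sigma(e_{l+1})\leq\sigma(e_{f(k_n)})\leq2$ by \eqref{eq: rank}. If $n<l$, then $d_\sigma(e_l)\leq\norm{\sigma}\leq m^l$. Thus $I$ contains the approximate unit $(e_l)$, and so it is dense. On the other hand, $d_\sigma(h)=\norm{\sigma}$ is unbounded on every $G_f$, so $h\notin I$.

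\smallskip
\emph{We have $A=I+\langle h\rangle$.} Let $x\in A_+$ and put $a=x^{1/8}$. Choose $l_1<l_2<\cdots$ with $(a-2^{-k})_+\precsim e_{l_k}$, and let $f(k)=l_k+2$. For each $k$, only finitely many $n$ satisfy $k_n\leq k$, so
\[
D_k=\bigcup\{G_{f,n}:k_n\leq k\}
\]
is countable and compact. Each $\sigma\in D_k$ has $\sigma(e_k)>1/2$ and $\sigma(e_{l_k+2})\leq4m\,\sigma(e_k)$. Lemma \ref{lmm: remainder} gives a positive contraction $w_k\in A_{l_k+1}$ with
\[
e_{l_k}\precsim e_k^{\oplus4m}\oplus(w_k-\tfrac14)_+\qquad\text{and}\qquad d_\sigma(w_k)\leq2^{-k}\quad(\sigma\in D_k).
\]

Let $p=\sum_k2^{-k}w_k$, and let $\sigma\in G_{f,n}$. The sum of the terms with $k<k_n$ lies in $A_{f(k_n)-1}$, while $\sigma\in D_k$ for all $k\geq k_n$. By \eqref{eq: rank} and \ref{C4},
\[
d_\sigma(p)\leq\sigma(e_{f(k_n)})+\sum_{k\geq k_n}2^{-k}\leq3.
\]
Hence $p\in I$. Moreover, $p\geq2^{-k}w_k$, so $(w_k-\frac14)_+\precsim(p-2^{-k-2})_+$ by \ref{C2}. Recalling that $e_k\sim(h-2^{-k-1})_+$, we obtain
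\[
(a-2^{-k})_+\precsim(h-2^{-3k})_+^{\oplus4m}\oplus(p-2^{-3k})_+\qquad(k\in\N).
\]
Theorem \ref{th: factorization} with $L=3$ gives $x=a^8\in\langle h,p\rangle\subset I+\langle h\rangle$. The positive elements span $A$, so $A=I+\langle h\rangle$.

\smallskip
By Zorn's lemma, there is an ideal $Q\supset I$ which is maximal among the ideals that do not contain $h$. A strictly larger ideal contains both $I$ and $h$, so it equals $A$. Thus $Q$ is a maximal ideal, and it is dense because $I$ is.
\end{proof}

\section{Ladders from dense maximal ideals}\label{sec-converse}

Throughout this section $A$ is separable, and $\cE$ is a set of traces on $A$. The traces may take the value $\infty$.

\begin{definition}
We say that $\cE$ \emph{determines comparison} if there is $c\in\N$ with the following property: whenever $a$ and $b$ are cut-downs in matrix algebras over $A$ and $d_\tau(a)\leq d_\tau(b)$ for all $\tau\in\cE$, we have $a\precsim b^{\oplus c}$.

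A sequence of traces converges \emph{locally} if it converges at every cut-down. We denote by $\cE^\circ$ the set of tracial states which are local limits of sequences of positive multiples of members of $\cE$.
\end{definition}

\begin{theorem}\label{th: converse}
If $\cE$ determines comparison and $A$ has a dense maximal ideal, then $\cE^\circ$ has long ladders.
\end{theorem}

We begin with a counterpart to Lemma \ref{lmm: tree}. It says that, without long ladders, sufficiently slow growth must be bounded growth.

\begin{lemma}\label{lmm: bounded-growth}
Suppose that $\cE^\circ$ does not have long ladders. For each $m\in\N$ there are $f\in\cF$ and $M\in\N$ with the following property. If $\tau\in\cE$ and $k\leq l$ satisfy
\begin{equation}\label{eq: slow}
0<\tau(e_k)<\infty\qquad\text{and}\qquad\tau(e_{f(j)})\leq m\,\tau(e_j)\quad(k\leq j\leq l),
\end{equation}
then $\tau(e_l)\leq M\tau(e_k)$.
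\end{lemma}

\begin{proof}
Put $S=\cE^\circ$ and $m'=2m^3$. In this proof, $\tau_i\to\sigma$ means convergence at each positive element of $\bigcup_kA_k$. This implies local convergence, since each cut-down is $z^*z$ with $zz^*$ in some $A_k$. The algebra $A_k$ is separable, and the restriction to it of a trace $\tau$ has norm at most $\tau(e_{k+1})$. Diagonal arguments therefore give two facts.
\begin{enumerate}[label={\normalfont{(\roman*)}}]
\item If $\limsup_i\tau_i(e_l)\leq m$ for every $l$, then a subsequence of $(\tau_i)$ converges to a trace of norm at most $m$.
\item The bounded traces which are limits of sequences from a given set of traces form a weak$^*$ sequentially closed set.
\end{enumerate}

An \emph{$(f,n)$-chain} for $\tau$ is a list $k_0<\dots<k_n$ such that $0<\tau(e_{k_0})<\infty$ and
\[
\tau(e_{f(k_i)})\leq m\,\tau(e_{k_i})\quad(0\leq i\leq n),\qquad2m\leq\frac{\tau(e_{k_{i+1}})}{\tau(e_{k_i})}\leq2m^2\quad(0\leq i<n).
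\]
Call $\Sigma\subset\cE$ \emph{$(k,n)$-rich} if, for every $f\in\cF$, some $\tau\in\Sigma$ has an $(f,n)$-chain starting at $k$. We shall use the following observation twice.
\begin{enumerate}[label={\normalfont{(\roman*)}},start=3]
\item Let $\Sigma_k\subset\cE$ for $k\in\N$. Suppose that for every $f\in\cF$ there are $k$ and $\tau\in\Sigma_k$ such that $\tau$ has an $(f,n)$-chain starting at $k$. Then $\Sigma_k$ is $(k,n)$-rich for some $k$.
\end{enumerate}
Otherwise, choose for each $k$ a function $f_k$ which shows that $\Sigma_k$ is not $(k,n)$-rich, and put $f(j)=\max_{k\leq j}f_k(j)$. An $(f,n)$-chain starting at $k$ is also an $(f_k,n)$-chain, which gives a contradiction.

\smallskip
\emph{Claim. If $\Sigma$ is $(k,n)$-rich, there are $\tau_i\in\Sigma$ such that $\tau_i/\tau_i(e_k)$ converges to a trace $\sigma$ with $1\leq\norm{\sigma}\leq m$ and $\sigma/\norm{\sigma}\in S_{m'}^n$.}
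\smallskip

For $n=0$, choose $\tau_i\in\Sigma$ with $0<\tau_i(e_k)<\infty$ and $\tau_i(e_i)\leq m\tau_i(e_k)$, and apply (i). Now assume the claim for $n$, and let $\Sigma$ be $(k,n+1)$-rich. For $l,j\in\N$, let $\Sigma_{l,j}$ consist of those $\tau\in\Sigma$ for which
\[
0<\tau(e_k)<\infty,\qquad\tau(e_l)\leq m\,\tau(e_k),\qquad2m\leq\tau(e_j)/\tau(e_k)\leq2m^2.
\]
Fix $l$. If $f(k)\geq l$ and $\tau\in\Sigma$ has an $(f,n+1)$-chain $k=k_0<k_1<\cdots$, then $\tau\in\Sigma_{l,k_1}$, and deleting $k_0$ leaves an $(f,n)$-chain. Every $f\in\cF$ is dominated by one with $f(k)\geq l$. So, by (iii), $\Sigma_{l,j}$ is $(j,n)$-rich for some $j$.

Apply the induction hypothesis to this set, and pass to a subsequence along which $\tau_i(e_j)/\tau_i(e_k)$ converges. We obtain a trace $\sigma_l$, which is a limit of traces $\tau/\tau(e_k)$ with $\tau\in\Sigma$, such that
\[
\sigma_l(e_k)=1,\qquad\sigma_l(e_l)\leq m,\qquad2m\leq\norm{\sigma_l}\leq2m^3,\qquad\sigma_l/\norm{\sigma_l}\in S_{m'}^n.
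\]
Along a subsequence, $\sigma_l\to\sigma$ in the weak$^*$ topology and $\norm{\sigma_l}\to\beta\in[2m,2m^3]$. Then $\sigma(e_k)=1$, and $\sigma(e_r)\leq m$ for all $r$, so $1\leq\norm{\sigma}\leq m$. By (ii), $\sigma$ is a limit of traces $\tau/\tau(e_k)$ with $\tau\in\Sigma$; in particular, $\sigma/\norm{\sigma}\in S$. Finally,
\[
\frac{\sigma_l}{\norm{\sigma_l}}\longrightarrow\lambda\,\frac{\sigma}{\norm{\sigma}},\qquad\text{where }\lambda=\frac{\norm{\sigma}}{\beta}\in\Bigl[\frac1{m'},\frac12\Bigr].
\]
This proves the claim.

\smallskip
Choose $n$ with $S_{m'}^n=\emptyset$, and put $M=(2m^2)^n$. Suppose that no $f\in\cF$ has the required property. Given $f$, take $\tau$, $k$ and $l$ satisfying \eqref{eq: slow} with $\tau(e_l)>M\tau(e_k)$. Put $k_0=k$, and let $k_{i+1}$ be the least $j$ with $\tau(e_j)\geq2m\,\tau(e_{k_i})$. Inductively, for $i<n$ we have $k_i<k_{i+1}\leq l$ and
\[
\tau(e_{k_{i+1}})\leq m\,\tau(e_{k_{i+1}-1})\leq2m^2\,\tau(e_{k_i}).
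\]
So $k_0<\dots<k_n$ is an $(f,n)$-chain for $\tau$. By (iii), $\cE$ is $(k,n)$-rich for some $k$, and the claim contradicts $S_{m'}^n=\emptyset$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th: converse}]
Let $Q$ be a dense maximal ideal, and suppose that $\cE^\circ$ does not have long ladders. There is a strictly positive element outside $Q$: if $h_0$ is strictly positive and $x\in A_+\setminus Q$, then $h_0$ or $h_0+x$ is one. Scaling it and taking a root, we may choose the strictly positive contraction $h$ so that $h^6\notin Q$. By maximality, $A=Q+\langle h\rangle$. Write $n_\tau(x,t)=d_\tau((|x|-t)_+)$.

For each $m$, let $f_m$ and $M_m$ be given by Lemma \ref{lmm: bounded-growth}. Put
\[
F(k)=\max_{i\leq k}f_i(2k)\qquad\text{and}\qquad g=\sum_{k=1}^\infty2^{-k}e_{F(k)+1}.
\]
By \ref{C2}, $e_{F(k)}\precsim(g-2^{-k-1})_+$. Write $g=q+\sum_{i=1}^mu_ihv_i$ with $q\in Q$ and $u_i,v_i\in\widetilde A$. Lemma \ref{lmm: converse-fact} gives $s\in\N$ such that $n_\tau(g,2^st)\leq n_\tau(q,t)+m\,n_\tau(h,t)$ for all $\tau$ and $t$. Taking $t=2^{-j}$ and using \eqref{eq: rank}, we get
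\[
\tau(e_{F(j-s-1)})\leq n_\tau(q,2^{-j})+m\,\tau(e_j)\qquad(j>s+1).
\]
Let $f=f_{m+1}$ and $M=M_{m+1}$. There is $j_0>s+1$ such that $F(j-s-1)\geq f(j)$ for all $j\geq j_0$. Thus, for every $\tau\in\cE$,
\begin{equation}\label{eq: growth}
\tau(e_{f(j)})\leq n_\tau(q,2^{-j})+m\,\tau(e_j)\qquad(j\geq j_0).
\end{equation}

We show that, for all $\tau\in\cE$ and $l\in\N$,
\begin{equation}\label{eq: absorbed}
\tau(e_l)\leq(m+1)M\bigl(n_\tau(q,2^{-l})+\tau(e_{j_0})\bigr).
\end{equation}
Put $P=n_\tau(q,2^{-l})$. We may assume that $l\geq j_0$, that $P$ and $\tau(e_{j_0})$ are finite, and that $\tau(e_l)>P$. Let $k$ be the least index in $[j_0,l]$ with $\tau(e_k)>P$. Either $k=j_0$, or \eqref{eq: growth} gives
\[
\tau(e_k)\leq P+m\,\tau(e_{k-1})\leq(m+1)P.
\]
In both cases $0<\tau(e_k)<\infty$. For $k\leq j\leq l$ we have $n_\tau(q,2^{-j})\leq P<\tau(e_j)$, so $\tau(e_{f(j)})\leq(m+1)\tau(e_j)$ by \eqref{eq: growth}. Lemma \ref{lmm: bounded-growth} yields $\tau(e_l)\leq M\tau(e_k)$, and \eqref{eq: absorbed} follows.

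Now $n_\tau(h,2^{-l})\leq\tau(e_l)$ and $\tau(e_{j_0})\leq n_\tau(e_{j_0+1},4^{-l})$, while $(|q|-2^{-l})_+\sim(q^*q-4^{-l})_+$. Since $\cE$ determines comparison, \eqref{eq: absorbed} gives $r\in\N$ such that
\[
(h-2^{-l})_+\precsim\bigl((q^*q-4^{-l})_+\oplus(e_{j_0+1}-4^{-l})_+\bigr)^{\oplus r}\qquad(l\in\N).
\]
By Theorem \ref{th: factorization} with $L=2$, we have $h^6\in\langle q^*q,e_{j_0+1}\rangle$. The dense ideal $Q$ contains $e_{j_0+1}$ as well as $q^*q$. Hence $h^6\in Q$, which is a contradiction.
\end{proof}

\section{Algebras whose maximal ideals are closed}\label{sec-sharp}

It remains to check the hypotheses of Theorem \ref{th: converse}. We use the family $(\tau_t)_{t\in K}$ from Section \ref{sec-prel}. Strict comparison for $B$ means that $a\precsim b$ whenever $a,b$ are positive matrices over $B$ with $d_\tau(a)<d_\tau(b)$ for all $\tau\in T(B)$.

\begin{lemma}\label{lmm: fibres}
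Let $A$ be as in Theorem \ref{th: characterization}, and put $\cE=\{\tau_t:t\in K\}$.
\begin{enumerate}[label={\normalfont{(\alph*)}}]
\item The set $\cE$ determines comparison.
\item If $c_i>0$ and $c_i\tau_{t_i}$ converges locally to a non-zero bounded trace $\sigma$, then a subsequence of $(t_i)$ converges to some $t\in K$, and $\sigma$ is a multiple of $\tau_t$. In particular, $\cE^\circ\subset\partial T(A)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Let $a,b\in M_r(A)$ be cut-downs with $d_{\tau_t}(a)\leq d_{\tau_t}(b)$ for all $t$.

In case (I), the rank of $a(t)$ is finite and is at most that of $b(t)$. So for each $t$ there is $z\in M_r(A)$ such that $z^*bz-a$ vanishes at $t$. Given $\varepsilon>0$, this element has norm less than $\varepsilon$ in all fibres near $t$. Outside the compact support of $a$ we can use $z=0$. We obtain a finite open cover of $K$, with one such $z$ for each member.

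Put $n=\dim K$. The cover has a finite open refinement $(V_\alpha)$ that splits into $n+1$ families of pairwise disjoint sets. Let $z_\alpha$ be the element attached to $V_\alpha$, and let $(\psi_\alpha)$ be a subordinate partition of unity. For $0\leq i\leq n$, let $Z_i$ be the sum of the elements $\psi_\alpha^{1/2}z_\alpha$ over the $i$th family. Then
\[
\sum_{i=0}^nZ_i^*bZ_i=\sum_\alpha\psi_\alpha z_\alpha^*bz_\alpha
\]
is within $\varepsilon$ of $a$. Hence $a\precsim b^{\oplus(n+1)}$.

In case (II), $a$ and $b$ are Cuntz equivalent to positive matrices over $B$. Every $\tau\in T(B)$ is the barycentre of a probability measure on $K$. By monotone convergence, $d_\tau(a)\leq d_\tau(b)$. If $b=0$, then $a=0$, because $B$ is simple. Otherwise $d_\tau(a)<2d_\tau(b)$ for all $\tau\in T(B)$, and so $a\precsim b\oplus b$.

(b) Choose a cut-down $y$ with $\sigma(y)>0$. By \ref{T1}, the points $t_i$ eventually lie in a compact set, so we may assume that $t_i\to t$. Choose a cut-down $y'$ with $\tau_t(y')>0$. Then $c_i\to c=\sigma(y')/\tau_t(y')$. Thus $\sigma=c\tau_t$ on all cut-downs, and hence everywhere by lower semicontinuity. The last assertion follows from \ref{T2}.
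\end{proof}

\begin{proof}[Proof of Theorem \ref{th: characterization}]
One direction is Theorem \ref{th: main}. For the other, Theorem \ref{th: converse} and Lemma \ref{lmm: fibres} show that the subset $\cE^\circ$ of $\partial T(A)$ has long ladders. Then so does $\partial T(A)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor: threshold}]
If (a) fails, then (b) and (c) fail by Lemma \ref{lmm: realization} and Theorem \ref{th: main}.

Assume (a). Then $K$ is countable, and so it is zero-dimensional. Simple unital AF algebras have strict comparison. Therefore Lemma \ref{lmm: fibres} applies to every non-zero algebra $A$ in (b) or (c). Put $S=\cE^\circ$ and fix $m$. We show by induction on $n$ that each member of $S_m^n$ equals $\sigma_t$ for some $t\in K^{(n)}$.

The case $n=0$ is contained in Lemma \ref{lmm: fibres}(b). If $\sigma\in S_m^{n+1}$, then $\sigma_{t_i}\to\lambda\sigma$ for some $t_i\in K^{(n)}$ and $0<\lambda\leq1/2$. By Lemma \ref{lmm: fibres}(b), we may assume that $t_i\to t$ and $\sigma=\sigma_t$. Since $\lambda\neq1$, we have $t_i\neq t$ for large $i$, and so $t\in K^{(n+1)}$.

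Thus $S$ does not have long ladders. By Theorem \ref{th: converse}, all maximal ideals of $A$ are closed.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th: few-traces}]
Let $\cE$ be the set of all traces on $A$. There is $n\geq0$ such that, for $a,b\in(A\otimes\cK)_+$,
\[
d_\tau(a)\leq\tfrac12d_\tau(b)\text{ for all }\tau\in\cE\qquad\Longrightarrow\qquad a\precsim b^{\oplus(n+1)}.
\]
If $A$ has nuclear dimension $n$, this is Robert's $n$-comparison theorem \cite{Robert}. If $A$ is $\mathcal{Z}$-stable, it holds with $n=0$, by R\o rdam's theorem that the Cuntz semigroup is almost unperforated \cite{Rordam04}; see also \cite{ERS}. These results are stated for lower semicontinuous $2$-quasitraces, which are traces because $A$ is exact \cite{Haagerup, BK}. Hence $\cE$ determines comparison, with $c=2(n+1)$.

The traces of norm at most one form a weak$^*$ compact convex set whose non-zero extreme points are the members of $\partial T(A)$. If $\partial T(A)$ is finite, the Krein--Milman theorem shows that $T(A)$ spans a finite-dimensional space. A weak$^*$ limit of tracial states then has norm one, so $\cE^\circ$ does not have long ladders. Theorem \ref{th: converse} completes the proof. A stable $C^*$-algebra has no tracial states, so it is covered by this argument.
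\end{proof}

\end{document}
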